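\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Construction}[Theorem]{Construction}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\Cyc}{\operatorname{Cyc}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title{On the convergence of categorical potentials in all genera}
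\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\mathcal C$ be a smooth and proper $\ZZ$-graded Calabi--Yau dg category over $\CC$, and let $\cH$ be its Hochschild homology. Fix a homogeneous splitting of the noncommutative Hodge filtration. The construction of Costello \cite{Co}, in the form given by C\u ald\u araru, Costello and Tu \cite{CCT}, \cite{CT}, attaches to these data the categorical enumerative invariants
\[
\langle a_1,\dots,a_n\rangle_g\in\CC,\qquad a_i\in\cH[u].
\]
For a Fukaya category they are expected to be the Gromov--Witten invariants. For the derived category of a Calabi--Yau variety they serve as a definition of the B-model in genus $g$. Their generating function $F_g$ is a formal power series. One expects it to be the Taylor series of a holomorphic function on the moduli space of $\mathcal C$, whose tangent space is $HH^2(\mathcal C)\subset HH^\bullet(\mathcal C)\simeq\cH$. The purpose of this paper is to prove this. In its simplest form the result reads as follows (Theorem~\ref{main} allows further insertions and descendants).

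\begin{Theorem}
For every $g\ge0$ the series $F_g(t)=\sum_n\frac1{n!}\langle t,\dots,t\rangle_g$ converges in a neighborhood of the origin of $HH^2(\mathcal C)$.
\end{Theorem}

The earlier work known to us concerns semisimple or geometric situations. In Gromov--Witten theory, Coates and Iritani \cite{CI} deduce convergence in higher genus from convergence in genus zero when the quantum product is generically semisimple. Categorical potentials of genus zero are identified with geometric ones for $A_n$-singularities in \cite{CLT}, and for semisimple Fukaya categories in \cite{AT1}. For families of Calabi--Yau threefolds, the dependence of the invariants on the complex structure is described in \cite{ST} (see also \cite{GB}). A general category has no such geometry. Its deformations are curved and need not come from an algebraic family. The proof has two parts.

(I) The invariants are defined by means of string vertices, which are constructed recursively and come with no estimate. We eliminate them. We let periodic cyclic chains act on the symmetric algebra of Connes' complex by an explicit sum over ribbon graphs, and we prove that this action computes the invariants in all genera. The weights are integrals of Kontsevich's connection form on the space of polygons \cite{Ko}, and are related to the cocycles of Igusa \cite{Ig}. The weights attached to $u^k$ decay like $1/k!$. The idea of recovering closed string amplitudes from cyclic words is present in the work of Costello and Li \cite{CL}.

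(II) Smoothness provides contractions of the Hochschild complexes which change a word only near its two ends. Their commutators with derivations are bounded operators. This yields a convergent versal family of cyclic $A_\infty$-structures, and cycles whose $u^k$-coefficients grow like $k!$. Convergent $A_\infty$-structures and their Darboux theorem were studied by van Garderen \cite{vG}.

The two factorials cancel. After the action of (I) is expanded around the family of (II), each genus is determined by finitely many linear equations with convergent coefficients. We use the $\ZZ$-grading in this last step. We do not claim that the radius of convergence is independent of $g$.

\section{Preliminaries}

\subsection{Convention and Notation}
All vector spaces are $\ZZ$-graded and defined over $\CC$. Maps are homogeneous, completions are taken degree by degree, and signs follow the Koszul rule. Overall shifts are omitted. We use the following symbols.

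\begin{itemize}
\item $A$: a finite-dimensional minimal cyclic $A_\infty$-algebra which is homologically unital and smooth. The invariants of $\mathcal C$ are by definition those of a strictly unital model of this kind (see \cite{KS}, \cite{AT2}).

\item $R=\CC\langle\langle x_1,\dots,x_N\rangle\rangle$: the completed tensor algebra of $A[1]^*$, with maximal ideal $\fm$. The $A_\infty$-structure is a derivation $Q$ with $Q^2=0$ and $Q(x_i)\in\fm^2$. The Hochschild cochain complex is $\Der(R)$.

\item $\Omega^p$: the cyclic $p$-forms on $R$ (see \cite{KS}). The Euler vector field gives a contraction $\kappa$ of $(\Omega^\bullet/\CC,d)$. The pairing of $A$ is a constant symplectic form $\omega_0\in\Omega^2$.

\item $\Cyc=\Omega^0/\CC$: the cyclic cochains. The Hamiltonian of $Q$ is denoted by $m$, and $\Cyc$ is graded so that $m$ has degree zero. It is the dual of Connes' complex $V$ of nonempty cyclic words in $A$.

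\item $(L,b,B)$: the non-unital Hochschild mixed complex. It is spanned by the chains $a_0[a_1|\cdots|a_n]$, $n\ge0$, and $e[a_1|\cdots|a_n]$, $n\ge1$, where $e$ is an adjoined unit. If $A$ is strictly unital, $e\mapsto1$ defines a quasi-isomorphism to the normalized complex $\bar L$.

\item $L_+=L[[u]]$ and $L_-=u^{-1}L[u^{-1}]=L((u))/L_+$, with differential $b+uB$. We write $\alpha=\alpha_++\alpha_-$. The usual quasi-isomorphism $\pi:L_-\to V$ sends $u^{-1}a_0[a_1|\cdots|a_n]$ to the cyclic word $a_0\cdots a_n$ and the other generators to zero. For $q\in L_-$ we write $Bq$ for $B$ of the coefficient of $u^{-1}$. It depends only on $\pi q$.

\item $\cH=HH_\bullet(A)$. By Kaledin's theorem \cite{Ka}, $H(L_+)$ is free over $\CC[[u]]$. The splitting is a homogeneous isomorphism $s:\cH[[u]]\to H(L_+)$ which is the identity modulo $u$ and respects the pairings.

\item $T$: the degree zero part of $H(\Cyc)\simeq\cH[[u]]$. Thus $T\simeq\bigoplus_{k\ge0}HH^{2-2k}(A)u^k$ is finite-dimensional and contains $HH^2(A)$.
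\end{itemize}

\subsection{Graphs}
By a graph we mean a ribbon graph, possibly with legs, whose vertices are black or white. Suppose that the legs are labelled by elements of $A$. We place the inverse of the pairing on each edge, evaluate $m$ on the cyclic word around each black vertex, and keep the cyclic word around each white vertex. The result lies in $\Sym(V)$. To \emph{insert} a word into a face means to attach its letters as new legs at the corners of the face, in all ways that respect their cyclic order.

These operations make sense for the tautological algebra in the dg PROP of cyclic $A_\infty$-algebras. There, graphs whose black vertices have valence at least three are linearly independent, and the differential expands a black vertex. An identity which holds in this setting is called \emph{universal}. In such an identity $b$ includes the differential of the PROP.

There are four connected graphs with one edge and no legs which act nontrivially: the segment with one white end, the segment with two white ends, the loop at a black vertex, and the loop at a white vertex. Inserting one factor into each face, we obtain odd differential operators $b$, $\delta$, $\Delta$ and $\mu$ on $\Sym(V)$. Give $V$ weight one and $\hbar$ weight two, and let $\cF$ be the completion of $\Sym(V)[\hbar]$. The operator
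\[
D=b+\delta+\hbar\Delta+\hbar\mu
\]
satisfies $D^2=0$ universally (see \cite{Ba}, \cite{CFL}, \cite{MW}). We give $\hbar$ the even degree for which $D$ is homogeneous. We write $\cF_W$ for the quotient of $\cF$ by the part of weight $>W$.

Graphs are oriented by an ordering of their edges up to even permutations. The operation of an oriented graph with only white vertices is a summand of the composite of its one-edge operations, and this fixes its sign. Antisymmetry in the edges is the identity $(\delta+\hbar\mu)^2=0$. Black vertices add no sign, because $m$ has degree zero.

\subsection{Categorical enumerative invariants}
Assume that $A$ is strictly unital. Let $\bar\cF$ be the completion of $\Sym(\bar L_-)[\hbar]$. For $a\in\bar L_+$, let $\partial_a$ be the derivation given by the residue of the Mukai pairing with $a$. Let $\Delta$ be the second order operator given by $(q,q')\mapsto\partial_{Bq}q'$. Put $D_0=b+uB+\hbar\Delta$. Then $\cA_0(\alpha)=\alpha_-+\hbar\partial_{\alpha_+}$ is a chain map $\bar L((u))\to\End(\bar\cF,D_0)$. We recall what we need from \cite{CCT}, \cite{CT}.

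\begin{enumerate}
\item[(a)] Graphs with $k\ge1$ framed faces and $l$ framed white vertices act universally by maps $\bar L^{\otimes k}\to\bar L^{\otimes l}$ (see also \cite{KS}, \cite{WW}). The framing of a face is a leg which receives $a_0$, and the other letters are inserted into the face. The framing of a white vertex is the half-edge, or the added unit, at which the output starts. A black vertex of valence $v\ge3$ has degree $v-3$, and a white one has degree $v-1$.

\item[(b)] The string vertices give maps $\hat\beta_{g,k,l}:\Sym^k(\bar L_+[1])\to\Sym^l(\bar L_-)$ for $k\ge1$ and $2g-2+k+l>0$. Each is a finite combination of connected graphs of genus $g$ with powers of $u^{-1}$, of total degree $6g-7+3k+2l$. The map $\hat\beta_{0,1,2}$ is half the operation of the tripod. The sum $\hat\beta$ is a Maurer--Cartan element. The differential is the sum of $b+uB$, $\hbar\Delta$ and the map $\iota$ which turns an output into an input by the residue pairing. The bracket feeds $j\ge1$ outputs into inputs through $B$, with the factor $\hbar^{j-1}$.

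\item[(c)] The element $\hat\beta$ is gauge equivalent to $\iota\beta$, where $\beta\in\bar\cF$ has weight $\ge3$ and $D_0e^{\beta/\hbar}=0$. The splitting identifies the homology of $D_0$ with the formal functions on $\cH[[u]]$. Here $s(u^{-1}\cH[u^{-1}])$ acts by multiplication by linear functions, and $s(a)$ acts by $\hbar\partial_a$ for $a\in\cH[u]$. Up to a scalar, the class of $e^{\beta/\hbar}$ is $e^{F/\hbar}$ with $F=\sum_g\hbar^gF_g$. The invariants are the Taylor coefficients of the $F_g$.
\end{enumerate}

Choose homogeneous cycles $\alpha_1,\alpha_2,\dots$ which represent a basis of $s(u^{-1}\cH[u^{-1}])$. They are the coordinates on $\cH[[u]]$. For $a\in\cH[u]$ we also write $a$ for a cycle representing $s(a)$.

\begin{Definition}
Let $(\cF,D)$ be a complex filtered by weight, with a cycle $1$ and a chain map $\cA$ from periodic cyclic chains to $\End(\cF,D)$. We say that $(\cF,D,\cA)$ \emph{computes the invariants} if for all $a_1,\dots,a_k\in\cH[u]$ and all $W$ we have
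\begin{equation}\label{computes}
\cA(a_1)\cdots\cA(a_k)1=G\bigl(\cA(\alpha_1),\cA(\alpha_2),\dots\bigr)1\quad\text{in }H(\cF_W),
\end{equation}
where $G=e^{-F/\hbar}\,\hbar\partial_{a_1}\cdots\hbar\partial_{a_k}e^{F/\hbar}$ and the monomials in the $\cA(\alpha_i)$ are ordered by their indices.
\end{Definition}

\begin{Construction}\label{CTconstruction}
For $x:\Sym^k(\bar L_+[1])\to\Sym^l(\bar L_-)$, let $\langle x\rangle$ be the operator on $\bar\cF$ which feeds $k$ factors into $\hbar^{k-1}x$ through $B$. Let $\langle x\rangle_a$ be the operator which feeds $a\in\bar L_+$ into one input and $k-1$ factors into the others. With $\hat\beta=\sum\hbar^g\hat\beta_{g,k,l}$ we put
\[
D'=D_0+\langle\hat\beta\rangle,\qquad \cA'(\alpha)=\cA_0(\alpha)+\langle\hat\beta\rangle_{\alpha_+}.
\]
\end{Construction}

\begin{Lemma}\label{CTlemma}
We have $D'^2=0$, and $\cA'$ is a chain map. Both identities are universal. The triple $(\bar\cF,D',\cA')$ computes the invariants.
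\end{Lemma}

\begin{proof}
The map $x\mapsto\langle x\rangle$ carries the bracket in (b) to the commutator, and the differential to $[D_0,-]$. The map $x\mapsto\langle x\rangle_a$ is a derivation over it. It carries the differential of $x$ to the signed sum of $[D_0,\langle x\rangle_a]$, $[\langle x\rangle,\hbar\partial_a]$ and $\langle x\rangle_{(b+uB)a}$. Finally $[\langle x\rangle,q]=\langle x\rangle_{Bq}$. Thus the two identities follow from the Maurer--Cartan equation.

For $\iota\beta$ in place of $\hat\beta$, the operators $D'$ and $\cA'$ are the conjugates of $D_0$ and $\cA_0$ by $e^{\beta/\hbar}$. In this case \eqref{computes} is a restatement of (c). A gauge equivalence is a Maurer--Cartan element over $\CC[\tau,d\tau]$. It gives a triple which maps to the triples at $\tau=0$ and $\tau=1$ by filtered quasi-isomorphisms preserving $1$.
\end{proof}

\section{An action on cyclic words}

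In this section $A$ need not be strictly unital.

\subsection{}
A \emph{marked graph} is a connected graph with at least one edge, a distinguished face, and a mark, which is a corner or a side of this face. We require that the distinguished face has no legs, that every other face has a leg, and that black vertices have valence at least three, legs included. Let $g$ be the genus, $f$ the number of other faces, $l$ the number of white vertices and $n$ the number of legs. By Euler's formula the number $E$ of edges satisfies
\begin{equation}\label{edges}
E\le3(2g+f+l+n).
\end{equation}

An oriented marked graph $x$ and a chain $a\in L$ define an operator $\rho(x)(a)$ of order $f$ on $\cF$. It matches the letters of $f$ factors with the legs of the other faces in all cyclic ways, inserts $a$ into the distinguished face, and multiplies by $\hbar^{g+f}$. The mark is used as follows.
\begin{itemize}
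\item If the mark is a corner, $a_0$ must lie in this corner, and the chains $e[\cdots]$ give zero.
\item If the mark is a side, we subdivide its edge by a new black vertex and put $a_0$ in the new corner on this side. For $e[a_1|\cdots|a_n]$ we do not subdivide, and insert the letters starting from the marked side.
\end{itemize}

We use the following rules for contracting an edge. Two distinct ends merge into one vertex, which is black only if both were black. A loop is pinched, so that its vertex splits into two white vertices. After contracting or cutting an edge we discard any component without edges.

\begin{Lemma}\label{graphdiff}
The operation $\partial\rho(x)=[D,\rho(x)]\mp\rho(x)b$ is universally the signed sum of the $\rho(y)$, where $y$ runs over the marked graphs from which $x$ is obtained by
\begin{enumerate}
\item contracting an edge which does not carry the mark,
\item sliding the mark from a side to an adjacent corner, or
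\item cutting into two legs an edge which does not border the distinguished face.
\end{enumerate}
Contracting and cutting the same edge have opposite signs. Moreover, $\rho(x)B$ is zero if the mark is a corner. If the mark is a side, $\rho(x)B$ is the sum of the operations of all corners of the distinguished face.
\end{Lemma}

\begin{proof}
Applying $D$ to outputs of $\rho(x)(a)$, or expanding a black vertex, produces all graphs which contract to $x$ along one edge, with the letters of $a$ attached. Remove these letters. We obtain a term of type (1), unless a new black vertex is left with valence one or two.

A univalent vertex cancels against the term of $\rho(x)(ba)$ in which the same letters are multiplied. A bivalent vertex lies on an edge. If it does not carry $a_0$, it arises once from each end of this edge, with opposite signs. If it carries $a_0$, it arises only from the marked corner, and gives (2) on the chains $a_0[\cdots]$. On $e[a_1|\cdots|a_n]$, the terms (2) come from the summands $a_1[a_2|\cdots]$ and $a_n[a_1|\cdots]$ of its boundary.

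Applying $D$ before $\rho(x)(a)$ gives (3). The new edge now comes at the other end of the ordering, so in the graded commutator its sign is opposite to that in (1). The terms in which $D$ and $\rho(x)(a)$ involve disjoint factors cancel. The assertions on $B$ hold because $B(a_0[a_1|\cdots|a_n])$ is the sum of all rotations of $e[a_0|\cdots|a_n]$.
\end{proof}

\subsection{}
A marked graph is \emph{polygonal} if each of its edges borders the distinguished face.

\begin{Construction}\label{action}
Let $x$ be polygonal. Let $\sigma_x$ be the simplex of edge lengths for which the distinguished face has perimeter one. A marked side counts here as two segments, separated by the marked point. Let $\ell_j$ be the lengths of the sides of the face, and let $\varphi_j\in\mathbf R/\ZZ$ be the distance from the marked point to the beginning of the $j$-th side. Following \cite{Ko}, put
\[
\theta=\pm\sum_j\ell_j\,d\varphi_j,\qquad\text{so that}\qquad d\theta=\mp\sum_{i<j}d\ell_i\wedge d\ell_j .
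\]
The sign is chosen so that $\theta$ has integral one over the circle of positions of the marked point. This circle is oriented so that the last assertion of Lemma~\ref{graphdiff} holds without a sign. We set
\[
w_k=\sum_{x}\Bigl(\int_{\sigma_x}\theta\wedge(d\theta)^k\Bigr)\,x,
\]
where $x$ runs over the polygonal graphs with $\dim\sigma_x=2k+1$. For $\alpha=\sum_ku^k\alpha^{(k)}\in L((u))$ we define
\[
\cA(\alpha)=\pi(\alpha_-)+\sum_{k\ge0}\epsilon^k\rho(w_k)(\alpha^{(k)}),
\]
where the sign $\epsilon$ is specified in the next proof. By \eqref{edges}, the sum is finite on each element of $\cF_W$.
\end{Construction}

\begin{Proposition}\label{chainmap}
The map $\cA:L((u))\to\End(\cF,D)$ is universally a chain map.
\end{Proposition}

\begin{proof}
We compute the coefficient of $\rho(y)$ in $\partial\rho(w_k)$ by Lemma~\ref{graphdiff}. At most one edge of $y$ does not border the distinguished face.

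Suppose that there is such an edge. An end of it which lies on the distinguished face meets at least two other half-edges. Hence contracting it and cutting it both give polygonal graphs. These have the same polygon, the same pairing of sides and the same mark. So their weights agree, and the coefficient is zero.

Suppose that $y$ is polygonal. The moves (1) and (2) give the facets of $\sigma_y$, and $\theta$ restricts to the corresponding form on each facet. By Stokes' formula the coefficient is $\pm\int_{\sigma_y}(d\theta)^{k+1}$. The form $d\theta$ does not involve the marked point. Thus the integral vanishes if the mark is a side. If the mark is a corner, integration along the circle shows that it is the sum of the integrals of $\theta\wedge(d\theta)^{k+1}$ over all side marks of the same graph. Therefore $\partial\rho(w_k)=\epsilon\rho(w_{k+1})B$. The sign $\epsilon$ does not depend on $k$, since all $w_k$ have the same parity. This proves the assertion on $L_+$.

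Finally, $\rho(w_0)(Bq)$ is the sum of the graphs with one edge, with $\pi q$ inserted into the distinguished face. These graphs are the white segment and the two loops. The sum is $[\delta+\hbar\Delta+\hbar\mu,\pi q]$, which proves the assertion on $L_-$.
\end{proof}

\begin{Lemma}\label{weights}
There is an absolute constant $C$ such that every coefficient of $w_k$ has absolute value at most $C^{k+1}/k!$.
\end{Lemma}

\begin{proof}
The face has at most $4k+4$ sides. The skew matrix with all entries above the diagonal equal to one has Pfaffian one. Hence $(d\theta)^k=\pm k!\sum_{|I|=2k}d\ell_I$. In the coordinates of $\sigma_x$, the form $\theta\wedge(d\theta)^k$ is therefore $k!$ times a sum of exponentially many monomials with bounded coefficients. The simplex has volume at most $1/(2k+1)!$, and $k!/(2k+1)!\le1/k!$.
\end{proof}

\section{Comparison with string vertices}

An automorphism of $R$ is \emph{tangent to the identity} if it is the identity modulo $\fm^2$.

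\begin{Proposition}\label{comparison}
If $A$ is strictly unital, then $(\cF,D,\cA)$ computes the invariants. This remains true after transforming $Q$ by an automorphism which is tangent to the identity and preserves $\omega_0$.
\end{Proposition}

We prepare two lemmas. Let $A$ be strictly unital, let $\cF'$ be the completion of $\Sym(L_-)[\hbar]$, and put $\Pi=\Sym(\pi):\cF'\to\cF$.

\begin{Lemma}\label{lift}
The operators $D'$ and $\cA'$ lift to $\cF'$ and $L((u))$, and Lemma~\ref{CTlemma} holds for the lifts. Moreover, $\Pi D'=D\Pi$.
\end{Lemma}

\begin{proof}
In (a), a unit placed on the framing leg of a face gives zero, with two exceptions. At a trivalent black vertex it erases this vertex. At the start of a white vertex it becomes the first letter of the output. Thus every operation of (a), applied to chains from $L$, has outputs in which a unit occurs only as the first letter of a longer word. Writing $e$ for this unit defines a lift to $L$. Graphs of this kind remain linearly independent in the normalized complex, so universal identities lift as well. The map $\cF'\to\bar\cF$ is a filtered quasi-isomorphism.

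Consider a term of $\hat\beta_{g,k,l}$ which survives when all inputs pass through $B$ and all outputs through $\pi$. It contains no power of $u^{-1}$, its framing legs lie at trivalent black vertices, and no output starts with a unit. Erase the framing legs and their vertices, and let $E$ be the number of remaining edges. By Euler's formula the degree of the graph is $6g-6+3k+2l-E$. By (b) we get $E=1$.

Hence $D'$ induces an operator $b+c_1\delta+c_2\hbar\Delta+c_3\hbar\mu$ on $\cF$. The constants $c_1$ and $c_2$ come from the tripod and from the Mukai pairing, and are nonzero. Since the square of this operator vanishes universally, $c_3=c_1c_2$. The constants $c_1,c_2$ reflect only the normalization of $V$ and $\hbar$, and we normalize so that both equal one. (Another normalization rescales $\hbar$ and the variables of $F$, and has no effect on convergence.)
\end{proof}

Let $\mathcal N$ be the space of universal operations $L_+\to\operatorname{Hom}(\cF',\cF)$ of the following form. Fix $g,f,l$, and fix for each of the $f$ factors its length, its power of $u$, and whether it begins with $e$. On such factors the operation is $\sum_ku^ka^{(k)}\mapsto\sum_k\rho(x_k)(a^{(k)})$. Here $x_k$ is a combination of marked graphs of type $(g,f,l)$, and $x_k=0$ for large $k$. In each graph the letters of each factor are assigned, in their cyclic order, to the legs of one face. The remaining factors are mapped by $\pi$.

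The space $\mathcal N$ is a complex. Indeed, Lemma~\ref{graphdiff} applies, except that (3) is replaced by precomposition with $D'$. This precomposition glues graphs to the legs and does not change the distinguished face.

\begin{Lemma}\label{acyclic}
The subcomplex $\mathcal N_0\subset\mathcal N$ of operations with $\rho(x_0)B=0$ is acyclic.
\end{Lemma}

\begin{proof}
Define the size of a factor to be three times its number of letters from $A$, plus twice its power of $u^{-1}$, plus one if it begins with $e$. The differential of $L_-$ lowers the size. We filter $\mathcal N$ by $2g+f+l$, then by the power of $\hbar$, then by the total size of the factors, and then by the number of edges. The first and third filtrations are complete. The second is finite, and so is the fourth by \eqref{edges}.

The associated graded complex splits according to the underlying graph without its mark. Let $C^0$ and $C^1$ be spanned by the corners and the sides of its distinguished face. Up to taking coinvariants of a finite group, the summand is
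\[
\cdots\longrightarrow C^0\longrightarrow C^1\xrightarrow{\ B\ }C^0\longrightarrow C^1 ,
\]
where the last two terms contain $x_0$. The map $C^0\to C^1$ is the coboundary of the polygon, and $B$ sends each side to the sum of all corners. This complex is exact except at the end, and the condition $\rho(x_0)B=0$ replaces the last term by the image of $C^0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{comparison}]
The chain maps $\Pi\cA'$ and $\cA\Pi$ on $L((u))$ agree on $L_-$. On $L_+$ both belong to $\mathcal N$. For $\Pi\cA'$, the framing leg which receives $a_0$ becomes a side mark if it lies at a trivalent black vertex after the other inputs are inserted, and a corner mark otherwise. This applies also to the term $\hbar\partial_a$, whose graph is a circle.

The difference is a chain map which vanishes on $L_-$, so it vanishes on $Bq$ for $q\in L_-$. It is thus a cycle in $\mathcal N_0$, and a boundary by Lemma~\ref{acyclic}. A primitive in $\mathcal N_0$, extended by zero on $L_-$, is a homotopy between $\Pi\cA'$ and $\cA\Pi$. Since $\Pi$ is a filtered quasi-isomorphism and $\Pi1=1$, the first assertion follows from Lemma~\ref{lift}.

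An automorphism as in the second assertion is the time one flow of a Hamiltonian $\gamma\in\Cyc$ of order at least three. Let $m_\tau$ be the transform of $m$ at time $\tau$. Then $m_\tau\pm d\tau\,\gamma$ is a cyclic $A_\infty$-structure over $\CC[\tau,d\tau]$. Proposition~\ref{chainmap} applies to it, being universal. Filtering by word length, we see that the evaluations at $\tau=0,1$ are quasi-isomorphisms on periodic cyclic chains and on $\cF_W$. They transport the splitting and \eqref{computes}.
\end{proof}

\section{Local homotopies}

\subsection{}
Let $\cO$ be a graded commutative power series ring in finitely many variables, and put $R_\cO=R\widehat\otimes\cO$. We give each $x_i$ order one and each variable of $\cO$ order $w\ge1$. For $\psi=\sum\psi_MM$, where $M$ runs over the monomials, put
\[
\|\psi\|_r=\sum|\psi_M|\,r^{\operatorname{ord}M},\qquad
\|\psi\|'_r=\sum(1+\operatorname{ord}M)|\psi_M|\,r^{\operatorname{ord}M}.
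\]
The norm of a tuple is the sum of the norms of its entries. We call $\psi$ \emph{convergent} if $\|\psi\|_r<\infty$ for some $r>0$. This does not depend on $w$. For $0<\lambda<1$ we have
\begin{equation}\label{cauchy}
\|\psi\|'_{\lambda r}\le(1-\lambda)^{-1}\|\psi\|_r .
\end{equation}
An operator has order $\ge c$ if it raises orders by at least $c$. Operator norms can be computed on monomials. Hence an operator of order $\ge c$ which is bounded for one radius is bounded for all smaller $r$, with norm $O(r^c)$. In particular, a convergent power series in a bounded operator of positive order is bounded for small $r$.

Let $\partial_i$ be the $\cO$-linear operator which deletes an initial letter $x_i$ and kills all other words. A \emph{local operator} is a matrix over the $\CC$-algebra generated by the $\partial_i$ and by the left and right multiplications by the $x_i$. A \emph{formal local operator} is a sum of local operators whose orders tend to infinity. The operator $1-\sum x_i\partial_i$ takes the constant term. It follows that every operator which vanishes on a power of $\fm$ is a formal local operator.

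Let $\fG$ be the Lie algebra of continuous derivations of $R_\cO$ which preserve $\cO$. We identify a derivation with the tuple of its values on the generators. It acts on tuples entry by entry.

\begin{Lemma}\label{commutator}
For a local operator $h$ there is $c$ such that $\|[\xi,h]\psi\|_r\le cr^{-c}\|\xi\|_r\|\psi\|_r$ for all $\xi\in\fG$ and $r\le1$.
\end{Lemma}

\begin{proof}
By the Leibniz rule it suffices to consider the generators. The commutator of $\xi$ with a multiplication by $x_i$ is a multiplication by $\xi(x_i)$. Also $[\xi,\partial_i]\psi=\pm\sum_j\partial_i\bigl(\xi(x_j)\partial_j\psi\bigr)$.
\end{proof}

\subsection{}
The next statement is the analytic consequence of smoothness that we need.

\begin{Proposition}\label{local}
Let $(K,\mathsf d)$ be one of the complexes $R$, $\Omega^1$, $\Der(R)$. Then $H(K)$ is finite-dimensional. There are an integer $\nu$, chain maps $i:H(K)\to K$ and $p:K\to H(K)$, and a formal local operator $\mathsf h$ of order $\ge-\nu$ such that
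\[
pi=1,\qquad[\mathsf d,\mathsf h]=1-ip,\qquad\mathsf hi=0,
\]
and $p$ vanishes on the elements of order $\ge\nu$.
\end{Proposition}

\begin{proof}
We have $K=M/[R,M]\simeq U\otimes R$ for a dg bimodule $M=R\widehat\otimes U\widehat\otimes R$ with $\dim U<\infty$. Namely, $M$ is $R\widehat\otimes R$, the bimodule of one-forms, or its dual. Such an $M$ is the dual of the bar construction of an $A_\infty$-bimodule $U^*$. Bimodule maps and their homotopies correspond to $A_\infty$-morphisms and their homotopies. The homotopy category of $A_\infty$-bimodules is the derived category of $A_+\otimes A_+^{op}$, where $A_+=A\oplus\CC e$.

Since $A_+\simeq A\times\CC$ is smooth, so is $A_+\otimes A_+^{op}$. Thus there is $\nu$ such that every object of this derived category is a retract of a $\nu$-fold extension of free modules. By the ghost lemma (see \cite{Ro}), a composite of $\nu$ morphisms which vanish on cohomology is zero.

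Each $M\fm^j$ is again a finite free dg bimodule, and the inclusion $M\fm^{j+1}\to M\fm^j$ has no linear term. Therefore $M\fm^\nu\to M$ has a null-homotopy which is a map of bimodules. Modulo commutators it sends $y\otimes v\psi$, where $y\in U$ and $v$ is a word of length $\nu$, to a sum of terms $y'\otimes v'\psi v''$. Extend it by zero on the words of length $<\nu$. We get a formal local operator $h_0$ such that the chain map $P=1-[\mathsf d,h_0]$ vanishes on $U\otimes\fm^\nu$.

Since $P$ is homotopic to the identity, $H(K)$ is finite-dimensional. Choose any $i,p',h'$ with $p'i=1$ and $[\mathsf d,h']=1-ip'$. Then $p=p'P$ and $\mathsf h=(h_0+h'P)(1-ip)$ have the required properties.
\end{proof}

\section{Convergent cyclic cochains}

In this section the variables $z$ of $\cO$ have degree zero, and $Q(z)$ is a convergent $\cO$-linear derivation of $R_\cO$ with $Q(z)^2=0$ and $Q(0)=Q$. It may have curvature. For a complex $K$ of power series we write $K^{an}$ for the subcomplex of convergent elements. We say that $K$ is \emph{good} if
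\[
H(K^{an})\otimes_{\CC\{z\}}\cO\longrightarrow H(K)
\]
is bijective. Since $\cO$ is flat over $\CC\{z\}$, this has the two-out-of-three property for short exact sequences which remain exact on convergent elements.

\begin{Proposition}\label{good}
\begin{enumerate}
\item The complexes $\Omega^1_\cO$ and $\Cyc_\cO^{\widehat\otimes n}$, $n\ge1$, are good.
\item Every homogeneous class in $H(L((u)))$ contains a cycle $\sum u^k\alpha^{(k)}$ such that, for some $C$ and all $k\ge0$, the words in $\alpha^{(k)}$ have length at most $C(k+1)$ and $\alpha^{(k)}$ has $\ell^1$-norm at most $C^{k+1}k!$.
\item The restriction $H(\Cyc_\cO)\to H(\Cyc)$ to $z=0$ is surjective.
\end{enumerate}
\end{Proposition}

Let $X=R_\cO\oplus\Omega^1_\cO$ be Quillen's complex \cite{Qu}. The differential of $X[[u]]$ is $\cL_{Q(z)}+b+ud$, where $b(\psi\,dx_i)=[\psi,x_i]$ and $d$ acts only on $R_\cO$. At $z=0$ it is dual to the mixed complex $L\oplus\CC e$. Modulo constants, $X[[u]]$ is a resolution of $\Cyc_\cO$ by means of the map $d:\Cyc_\cO\to\Omega^1_\cO$. On $X[[u]]$ we use the norms
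\[
\Bigl\|\sum_kc_ku^k\Bigr\|_r=\sum_k\|c_k\|_r\,r^k/k! .
\]
A continuous $\cO$-linear map is \emph{tame} if for every small $r$ it is bounded from $\|\cdot\|_r$ to $\|\cdot\|_{r'}$ for some $r'>0$. Composites and tensor products of tame maps are tame. A complex is \emph{tamely finite} if its identity is tamely homotopic to a tame composite through a bounded below complex of finite free $\cO$-modules with convergent differential. This property passes to tame retracts and tensor powers. It implies that the complex is good, because $H(K^{an})$ and $H(K)$ are then cut out by the same idempotent.

\begin{Lemma}\label{Xfinite}
The complexes $\Omega^1_\cO$ and $X[[u]]$ are tamely finite.
\end{Lemma}

\begin{proof}
Let $(K,\mathsf d)$ be $R_\cO$ or $\Omega^1_\cO$, and take $i,p,\mathsf h$ from Proposition~\ref{local} at $z=0$. Let $h$ be a local truncation of $\mathsf h$ and $i_0$ a polynomial truncation of $i$. If the truncations are long and $w$ is large, the congruences below hold to any prescribed order.

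The differential $\mathsf d$ is the sum of $Q(z)$, acting entry by entry, and a bounded operator. By Lemma~\ref{commutator} the chain map $S=[\mathsf d,h]$ is bounded, and $S\equiv1-ip$. Hence
\[
J=\tfrac12-\tfrac12(2S-1)\bigl(1+4(S^2-S)\bigr)^{-1/2}
\]
is a bounded idempotent chain map with $J\equiv ip$. Put
\[
\mathbf h=h(S+J)^{-1}(1-J),\qquad\mathbf i=Ji_0,\qquad\mathbf p=(p\mathbf i)^{-1}pJ .
\]
These maps are bounded, their orders are bounded below, and $[\mathsf d,\mathbf h]=1-J$. The idempotent $J-\mathbf{ip}$ has positive order, so it is zero. This proves the assertion on $\Omega^1_\cO$.

Now apply the perturbation lemma \cite{Cr} to the sum of the two contractions and the perturbation $b+ud$. In the resulting series $b$ and $d$ alternate. So the coefficient of $u^k$ is a sum of at most four products, each with $k$ factors $d$ and $O(k+1)$ bounded factors. Apply \eqref{cauchy} with $\lambda=2^{-1/k}$ to each factor $d$. The norm from radius $r$ to radius $r/2$ is then at most $C^{k+1}k!$. Thus the perturbed maps are tame. The resulting model is $H(X|_{z=0},\cL_Q)\otimes\cO[[u]]$, which has finite rank in each degree.
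\end{proof}

\begin{Lemma}\label{retraction}
The chain map $d:\Cyc_\cO\to X[[u]]$ has a tame retraction.
\end{Lemma}

\begin{proof}
Write $Q$ for $Q(z)$. Let $Y=\prod_nR_\cO\widehat\otimes(R_\cO/\cO)^{\widehat\otimes n}$ be the Hochschild complex of $R_\cO$. The quotient map $Y\to X$ commutes with $b$, $B$ and $Q$. With respect to $b$ it has the section $\psi\mapsto\psi$, $\psi\,dx_i\mapsto\psi[x_i]$. The standard contraction for a free algebra (cf.\ \cite{CQ}) is zero for $n=0$, and is given on words by
\[
h\bigl(v_0[v_1|\cdots|v_n]\bigr)=\sum_{v_n=v'x_iv''}\pm v''v_0[v_1|\cdots|v_{n-1}|v'|x_i].
\]
By the perturbation lemma, the section followed by $\sum_j(-h(Q+uB))^j$ is a chain map $X[[u]]\to Y[[u]]$.

The section and $h$ produce chains which have $n=0$ or end with a single letter. On these chains $h$ vanishes, and $hQ$ applies $Q$ only to the last letter. So $hQ$ is bounded on them. The operator $hB$ preserves the total number of letters, and has at most this many terms. As in Lemma~\ref{Xfinite}, a product of $j$ factors $hQ$ and $k$ factors $hB$ has norm at most $C^{j+k}k!$ from radius $r$ to radius $r/2$. It raises $n$ by $j+2k$.

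Next apply the map $v_0[v_1|\cdots|v_n]\mapsto v_0\,dv_1\cdots dv_n/n!$ to cyclic forms. It kills $b$ and carries $B$ to $d$. Keep the components $u^{n-1}\Omega^n_\cO$, $n\ge1$. We obtain a chain map
\[
\sigma:X[[u]]\longrightarrow\Bigl(\prod_{n\ge1}\Omega^n_\cO,\ d+\cL_Q\Bigr).
\]
The coefficient $c_q$ of $u^q$ contributes to $\Omega^n_\cO$ only through products with $q+k=n-1$. Since $q!\,k!\le n!$, the $n$-th component of $\sigma(c)$ has norm at most $C^n\|c\|_r$ at radius $r/4$. Thus $\sigma$ is tame, if forms are regarded as power series in $x$, $dx$ and $z$. For $c=d\psi$ we have $q=0$ and $n=1+j+2k=k+1$. This forces $j=k=0$, so $\sigma(d\psi)=d\psi$.

The tame automorphism $dx_i\mapsto dx_i\pm Q(x_i)$ conjugates $d+\cL_Q$ to $d$. Conjugating $\kappa$, we get a tame contraction $\kappa'$ of $(\prod_{n\ge0}\Omega^n_\cO/\cO,\ d+\cL_Q)$ which vanishes on $0$-forms. The $0$-form component of $\kappa'\sigma$ is a tame chain map to $\Cyc_\cO$. It sends $d\psi$ to $\kappa'(d+\cL_Q)\psi=\psi$.
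\end{proof}

\begin{proof}[Proof of Proposition~\ref{good}]
Part (1) follows from the two lemmas.

For (2), put $z=0$ and transpose the perturbed contraction of Lemma~\ref{Xfinite}. The coefficient of $u^k$ in each of its maps has order $\ge-C(k+1)$, so the transposes act on $(L\oplus\CC e)((u))$. Every homogeneous class is thus the image, under the transposed projection, of a homogeneous element of the finite model. Such an element is a Laurent polynomial in $u$. The bound on orders gives the bound on lengths. The norm estimate gives the bound on coefficients, since there are only exponentially many words of a given length.

For (3), take a minimal model of $X[[u]]$ over $\cO[[u]]$, with differential $\mathsf d$. By Kaledin's theorem $\mathsf d$ vanishes at $z=0$. Getzler's connection \cite{Ge} commutes with the cyclic differential and has a simple pole in $u$. On the minimal model this reads $u\,\partial\mathsf d/\partial z_i=[\mathsf d,\Gamma_i]$ for some matrices $\Gamma_i$ over $\cO[[u]]$. By induction on the order in $z$ we get $\mathsf d=0$. So every class of $X[[u]]$ at $z=0$ extends. At $z=0$ the constants split off, and (3) follows.
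\end{proof}

\section{A convergent versal family}

\begin{Proposition}\label{family}
After an automorphism of $R$ which is tangent to the identity and preserves $\omega_0$, the element $m$ is convergent and the following holds. There is a convergent $\phi(z)\in\Cyc[[z]]$ of degree zero, in finitely many variables of degree zero, such that
\[
\phi(0)=0,\qquad\{m+\phi,m+\phi\}=0,
\]
and the classes of the $\partial\phi/\partial z_i(0)$ span $T=H^0(\Cyc)$.
\end{Proposition}

We first disregard the pairing.

\begin{Lemma}\label{noncyclic}
There is a convergent family $Q(t)$, $t\in HH^2(A)$, with $Q(t)^2=0$ and bijective Kodaira--Spencer map, such that $Q(0)$ is conjugate to $Q$ by an automorphism tangent to the identity.
\end{Lemma}

\begin{proof}
Take $i,p,\mathsf h,\nu$ for $\Der(R)$ from Proposition~\ref{local}. Let $\cO=\CC[[t]]$ be the ring of formal functions on the whole graded space $HH^\bullet(A)[2]$, and let $w=\nu+2$. Homotopy transfer gives $\mathbf Q=Q+i(t)+O(t^2)$ in $\fG$ with $\mathbf Q^2=0$. Its restriction to $\cO$ is the minimal $L_\infty$-structure.

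On $\fG=\Der(R)\widehat\otimes\cO\oplus\Der(\cO)$, the operator $\ad_{\mathbf Q}$ is $(\xi,v)\mapsto([Q,\xi]\pm iv,0)$ plus terms of order $\ge w-1$. The leading part is contracted by $(\xi,v)\mapsto(\mathsf h\xi,\pm p\xi)$. Let $h$ be a long local truncation of this contraction, and put $K_P=1-[\ad_P,h]$ for $P\in\fG$. Then $K_{\mathbf Q}$ has positive order.

The entries of $[P,\xi]$ are $P(\xi_i)\mp\xi(P_i)$. Lemma~\ref{commutator} controls the first term. Hence there is $c\ge1$ such that for $r\le1$
\[
\|h\|_r\le cr^{-c},\qquad\|[\ad_P,h]\|_r\le cr^{-c}\|P\|'_r,\qquad\|[P,P]\|_r\le cr^{-c}\|P\|_r\|P\|_r',
\]
and such that these three operations lower orders by at most $c$.

Let $n\ge4c$ be large, and let $P_0$ be a polynomial congruent to $\mathbf Q$ modulo order $n+c$. Define $Y_j=P_j^2$ and $P_{j+1}=P_j-hY_j$. Since $[P_j,Y_j]=0$, we have
\[
Y_{j+1}=K_{P_j}Y_j+(hY_j)^2 .
\]
All $Y_j$ have order $\ge n$. Put $r_j=\frac r2(1+2^{-j})$ and $\varepsilon=\|Y_0\|_r=O(r^n)$. We claim that $\|Y_j\|_{r_j}\le4^{-j}\varepsilon$ if $r$ is small.

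Assume this up to $j$. In what follows the implied constants do not depend on $j$ or $r$. By \eqref{cauchy}, $\|hY_i\|'_{r_{i+1}}=O(2^{-i}r^{-c}\varepsilon)$ for $i\le j$. Thus $\|P_j-P_0\|'_{r_j}=O(r^{n-c})$. The operator $K_{P_0}$ is bounded and has positive order, so $\|K_{P_j}\|_{r_j}=O(r)$. Finally $\|(hY_j)^2\|_{r_{j+1}}=O(8^{-j}r^{n-3c}\varepsilon)$. The claim follows. So the $P_j$ converge at radius $r/2$ to an element $\mathbf Q'$ with $\mathbf Q'^2=0$, which is congruent to $\mathbf Q$ modulo order $n-c$.

Write $\mathbf Q'|_{t=0}=Q+\xi$, where $\xi$ has large order $k$. Then $p\xi=0$ and $[Q,\xi]=-\xi^2$, so $\xi=[Q,\mathsf h\xi]-\mathsf h(\xi^2)$. Conjugation by $\exp(\mathsf h\xi)$ replaces $\xi$ by an element of order at least $2k-2\nu-2>k$. By iteration, $Q+\xi$ is conjugate to $Q$ by an automorphism which is the identity to high order. After this conjugation the $t$-linear term of $\mathbf Q'$ still has the same image under $p$ as $i(t)$. Hence $\mathbf Q'$ is again a minimal $L_\infty$-model of $\Der(R)$.

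By the noncommutative Bogomolov--Tian--Todorov theorem (\cite{Iw}, see also \cite{AT1}), the Hochschild dg Lie algebra of a smooth and proper Calabi--Yau algebra is homotopy abelian. So $\mathbf Q'$ vanishes on $\cO$. We obtain $Q(t)$ by setting the variables of nonzero degree equal to zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{family}]
(Step 1) Use the coordinates of Lemma~\ref{noncyclic}, so that $Q=Q(0)$. The pairing becomes a formal closed $Q$-invariant form $\omega'$ with constant term $\omega_0$. Let $Z$ be the complex of closed cyclic $2$-forms over $\cO=\CC[[t]]$. There are exact sequences
\[
0\to\Cyc_\cO\xrightarrow{d}\Omega^1_\cO\xrightarrow{d}Z\to0,\qquad
0\to Z\to R_\cO/\cO\to\Cyc_\cO\to0,
\]
where $Z\simeq[R_\cO,R_\cO]$ by $d\eta\mapsto b\eta$. By the first sequence and Proposition~\ref{good} (1), $Z$ is good. The complex $R_\cO/\cO$ is acyclic because $A$ is homologically unital. By the second sequence and Proposition~\ref{good} (3), every class of $Z|_{t=0}$ extends to $Z$. Hence it extends to a convergent cocycle.

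Choose a convergent cocycle $\omega(t)$ which extends the class of $\omega'$. Choose convergent cocycles $\omega_i(t)$, $i\ge1$, which extend a basis of the cohomology of $Z|_{t=0}$ in the same degree.

(Step 2) We have $\omega(0)-\omega'=\cL_Qd\eta$, where $\eta$ is a formal $1$-form vanishing at the origin. The forms $\omega'_\tau=\omega'+\tau\cL_Qd\eta$ have constant term $\omega_0$, because $A$ is minimal. Solve $\iota_{v_\tau}\omega'_\tau=\eta$. The vector fields $\pm[Q,v_\tau]$ have order $\ge2$ and commute with $Q$. Their formal flow is tangent to the identity, preserves $Q$, and carries $\omega'$ to $\omega(0)$.

(Step 3) Put $z=(t,y)$ and $\omega_z=\omega(t)+\sum y_i\omega_i(t)$, and take $w=1$. The form $\omega_z-\omega_0$ is convergent and has positive order. Solve
\[
\iota_{v_\tau}\bigl(\omega_0+\tau(\omega_z-\omega_0)\bigr)=-\kappa(\omega_z-\omega_0).
\]
Contraction with $\omega_z-\omega_0$ is a bounded operator of norm $O(r)$. A geometric series therefore gives a solution with $\|v_\tau\|_r'=O(r^2)$ for $0\le\tau\le1$. For small $r$, Picard iteration in the Banach algebra with norm $\|\cdot\|_{r/2}$ integrates $v_\tau$ up to time one. We get a convergent change of coordinates which carries $\omega_z$ to $\omega_0$ and is tangent to the identity at $z=0$. In the new coordinates $Q(t)$ has a convergent Hamiltonian $m+\phi(z)$.

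(Step 4) Consider the exact sequence $0\to\Cyc\to\Der(R)\to Z|_{t=0}\to0$, whose second map is $v\mapsto\cL_v\omega_0$. The classes of the $\partial\phi/\partial y_i(0)$ are, up to sign, the images of the $\omega_i(0)$ under the connecting map. So they span the kernel of $H^0(\Cyc)\to HH^2(A)$. The classes of the $\partial\phi/\partial t_i(0)$ map to a basis of $HH^2(A)$.
\end{proof}

\section{Convergence result}

\begin{Theorem}\label{main}
Let $\mathcal C$ be a smooth and proper $\ZZ$-graded Calabi--Yau category over $\CC$ with a homogeneous splitting. For all $g\ge0$, $k\ge0$ and $a_1,\dots,a_k\in\cH[u]$, the series
\[
\sum_{n\ge0}\frac1{n!}\,\langle a_1,\dots,a_k,\underbrace{t,\dots,t}_n\rangle_g
\]
converges in a neighborhood of the origin of $T$. Equivalently, there is $C$ such that
\[
|\langle a_1,\dots,a_k,t_1,\dots,t_n\rangle_g|\le C^{n+1}\,n!\,\|t_1\|\cdots\|t_n\|\qquad(t_i\in T).
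\]
\end{Theorem}

\begin{proof}
By Proposition~\ref{comparison} we may compute the invariants with the convergent model of Proposition~\ref{family}. We may assume that $k\ge1$ and that the $a_j$ are homogeneous. We choose the cycles $a_j$ and $\alpha_i$ as in Proposition~\ref{good} (2). Fix $W$.

(Step 1) Let $\tau$ be the automorphism of the algebra $\cF[[z]]$ given by $q\mapsto q+\phi(z)(q)$ for $q\in V$. Put $D^\phi=\tau D\tau^{-1}$ and $\cA^\phi=\tau\cA\tau^{-1}$. In terms of graphs, each white vertex may now either remain an output or be evaluated against $\phi$. Since $\{m+\phi,m+\phi\}=0$, the operator $D^\phi$ is given by the formula for $D$ with $m+\phi$ in place of $m$. In particular it does not lower the weight.

A graph of genus $g$ with $f$ other faces and $l$ outputs raises the weight by $2g+f+l$. Therefore $\cA^\phi(\alpha_i)$ is the sum of a scalar $c_i(z)$ and an operator which raises the weight. A marked graph with $g=f=0$ is a tree without legs, so it has at least two white vertices. Hence
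\begin{equation}\label{period}
c_i(z)=\phi(z)(\pi\alpha_{i,-})+O(z^2).
\end{equation}
The series $c_i$ vanishes unless $\alpha_i$ has degree zero. So $c=(c_i)$ is a formal map to $T$. By \eqref{period} and Proposition~\ref{family}, its differential at the origin is surjective.

(Step 2) Call $\sum_Jz^J\psi_J\in\cF_W[[z]]$ \emph{moderate} if, for some $C$, each monomial of $\psi_J$ has at most $C(|J|+1)$ letters and $\psi_J$ has $\ell^1$-norm at most $C^{|J|+1}$. The pairing of a moderate element with a convergent cochain is a convergent series in $z$.

We claim that $\cA^\phi(\alpha)$ preserves moderate elements if $\alpha$ is as in Proposition~\ref{good} (2). Consider the terms of order $n$ in $z$. The numbers $g$, $f$ and $l$ are bounded in terms of $W$. At most $n$ vertices are evaluated against $\phi$, and there are $O(n+1)$ legs. By \eqref{edges} there are $O(n+1)$ edges. Hence only the $w_j$ with $j=O(n+1)$ occur, and the words of $\alpha^{(j)}$ have length $O(n+1)$. This bounds the number of letters of the result.

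The number of rooted ribbon graphs of bounded genus grows exponentially with the number of edges and legs. The numbers of colourings, of ways to insert the letters, and of ways to distribute the powers of $z$ are exponential in $n$ as well. The tensor contraction in each term is exponentially bounded, because $m$ and $\phi$ are convergent. The remaining factor is a coefficient of $w_j$ times the norm of $\alpha^{(j)}$. By Lemma~\ref{weights} it is at most
\[
\frac{C^{j+1}}{j!}\cdot C^{j+1}j! .
\]
This proves the claim. In particular each $c_i(z)$ converges, and the cycles
\[
\psi=\cA^\phi(a_1)\cdots\cA^\phi(a_k)1,\qquad
\psi_I=\hbar^{j}\bigl(\cA^\phi(\alpha_{i_1})-c_{i_1}\bigr)\cdots\bigl(\cA^\phi(\alpha_{i_n})-c_{i_n}\bigr)1
\]
are moderate. Here $I=(j;i_1,\dots,i_n)$ runs over the ordered monomials of weight $2j+n\le W$.

(Step 3) Filter $\cF_W[[z]]$ by weight and then by the power of $\hbar$. This is a finite filtration. Its quotients are the complexes $\hbar^j\Sym^n(V)[[z]]$, with the cyclic differential of $m+\phi$. At $z=0$ the leading terms of the $\psi_I$ form a basis of the homology of these quotients. Hence the $\psi_I$ define a homotopy equivalence from a complex of free $\cO$-modules with zero differential to $(\cF_W[[z]],D^\phi)$. There are only finitely many $I$ in each degree, since $\cH$ is finite-dimensional and $u$ has nonzero degree.

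The differential of the dual complex preserves convergent cochains. The quotients of the dual filtration are the $S_n$-invariants of $\Cyc_\cO^{\widehat\otimes n}$. By Proposition~\ref{good} (1) the dual complex is good. Thus in each degree there are convergent cocycles $\eta_{I'}$ for which the square matrix $(\eta_{I'}(\psi_I))$ is invertible over $\cO$. By Step 2 its entries converge, and so do the entries of its inverse.

(Step 4) Apply $\tau$ to \eqref{computes} with $W$ replaced by $W+M$. We get an identity in the homology of $\cF_W[[z]]/(z)^M$. Pairing it with $\eta_{I'}$ and letting $M$ grow, we obtain
\[
\eta_{I'}(\psi)=\sum_IG_I(z)\,\eta_{I'}(\psi_I),
\]
where the $G_I(z)$ are the coefficients of the expansion of $G$ in $\hbar$ and in the coordinates centered at $c(z)$. The left side converges by Step 2. By Step 3 all $G_I(z)$ converge. Since $W$ is arbitrary, $G(c(z))\in\CC\{z\}[[\hbar]]$.

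The series $\hbar^{k-1}\partial_{a_1}\cdots\partial_{a_k}F$ is a polynomial in the series $G$ attached to the subsets of $\{a_1,\dots,a_k\}$. Hence $(\partial_{a_1}\cdots\partial_{a_k}F_g)(c(z))$ converges for every $g$. Finally, $c$ is a holomorphic submersion at the origin, so it has a holomorphic section. This completes the proof.
\end{proof}

The monomials in \eqref{computes} form a homogeneous basis of $H(\cF_W)$, so each $F_g$ is homogeneous. The coordinates on $HH^i(\mathcal C)$ have degree $2-i$, and are odd for $i=1$. On $\bigoplus_{i\ge1}HH^i(\mathcal C)$ the series $F_g$ is therefore a polynomial in the coordinates with $i\ne2$. Its coefficients are series of the kind considered in Theorem~\ref{main}. We conclude:

\begin{Corollary}
For every $g$, the potential $F_g$ converges in a neighborhood of the origin of $\bigoplus_{i\ge1}HH^i(\mathcal C)$. In particular, for a smooth projective Calabi--Yau variety $X$ of any dimension, the categorical B-model potential of each genus converges on a neighborhood of the origin of $\bigoplus_{p+q\ge1}H^q(X,\wedge^pT_X)$.
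\end{Corollary}

\end{document}
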